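\documentclass[11pt]{article}

\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amsmath}
\usepackage[capitalise]{cleveref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{conjecture}[prop]{Conjecture}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bS}{\mathbf{S}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Span}{span}

\title{Small Doubling at One Scale Controls All Larger Scales in Locally Compact Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

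\begin{document}
\maketitle

\begin{abstract}
We show that if $S$ is a precompact symmetric open neighbourhood of the identity in a locally compact group, and $\mu(S^{2n})\le K\mu(S^n)$ for a single $n\ge n_0(K)$, then $\mu(S^{2m})\le Ce^{Chm}\mu(S^m)$ for every $m\ge n$, where $h$ is the exponential growth rate of $S$ and $C=C(K)$. This is the locally compact counterpart of a theorem of Breuillard and Tointon on discrete groups. We also obtain a Bishop--Gromov inequality for homogeneous Riemannian manifolds that involves only dimension and volume entropy, with no hypothesis on curvature. In particular, we prove the conjecture of Eldredge, Gordina and Saloff-Coste that compact Lie groups are uniformly doubling.
\end{abstract}

\section{Introduction}
The \emph{Bishop--Gromov} inequality implies that in a complete Riemannian $d$-manifold with Ricci curvature at least $-(d-1)\kappa^2$, the volumes of concentric balls of radii $r\le R$ satisfy $V(R)\le(R/r)^de^{(d-1)\kappa R}V(r)$. Thus an infinitesimal hypothesis controls growth at every scale. Cayley graphs obey a similar principle, in which small doubling of one ball takes the place of curvature.

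\begin{theorem}[Breuillard--Tointon {\cite[Theorem 1.1]{bt}}, Tessera--Tointon \cite{tt}]\label{thm:bt}
For every $K\ge1$ there exist $n_0$ and $C$ such that if $S$ is a finite symmetric subset of a group containing the identity, and $|S^{2n}|\le K|S^n|$ for some $n\ge n_0$, then $|S^{2m}|\le C|S^m|$ for all $m\ge n$.
\end{theorem}

Breuillard and Tointon assumed a bound on $|S^{2n+1}|$. Tessera and Tointon weakened this hypothesis by proving that small doubling of a large ball implies small tripling, and they did so in every locally compact group. \cref{thm:bt} itself has been extended to vertex-transitive graphs \cite{ttTrof} and considerably refined \cite{tao.inv,ttBalls}, but it is false for locally compact groups. Indeed, the powers of a tiny ball in $\mathrm{SL}_2(\R)$ grow like Euclidean balls for a long time, and then grow exponentially.

We show here that exponential growth is the only obstruction, and that its rate determines the scale at which doubling breaks down. Throughout, a \emph{symmetric neighbourhood} is a precompact symmetric open set containing the identity, and Haar measures are left Haar measures. The \emph{entropy} of a symmetric neighbourhood $S$ is $h(S)=\lim_{m\to\infty}\frac1m\log\mu(S^m)$; the limit exists by \cite{guivarch}.

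\begin{theorem}\label{thm:main}
For every $K\ge1$ there exist $n_0$ and $C$ such that the following holds. Let $G$ be a locally compact group with Haar measure $\mu$, and let $S\subseteq G$ be a symmetric neighbourhood such that $\mu(S^{2n})\le K\mu(S^n)$ for some integer $n\ge n_0$. Then
\[
\mu(S^{2m})\le Ce^{Ch(S)m}\mu(S^m)\qquad\text{for all }m\ge n.
\]
In particular, if $G$ is compact, or more generally if $h(S)=0$, then $\mu(S^{2m})\le C\mu(S^m)$ for all $m\ge n$.
\end{theorem}

The exponential factor has the correct form. Ruzsa's covering argument gives $S^{3m}\subseteq XS^{2m}$ with $|X|\le\mu(S^{4m})/\mu(S^m)$, and iterating this inclusion gives $e^{h(S)m}\le|X|$. Under the hypotheses of \cref{thm:main} we therefore have
\[
h(S)m\le\log\frac{\mu(S^{4m})}{\mu(S^m)}\ll_K1+h(S)m\qquad(m\ge n).
\]
It is also necessary that $n$ be large. If $\Z$ acts on $(\R/\Z)^2$ by a hyperbolic matrix then $(\R/\Z)^2\rtimes\Z$ has linear growth, but it has thin generating sets of bounded doubling whose powers grow exponentially for as long as we please.

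The hypothesis of \cref{thm:main} holds automatically for very small balls in a homogeneous manifold, with $K$ depending only on the dimension. In this setting we obtain an almost optimal exponent. Write $V(r)$ for the volume of a ball of radius $r$, write $h=\lim_{r\to\infty}\frac1r\log V(r)$ for the \emph{volume entropy}, and set $D_d=\frac12d(d-1)+1$.

\begin{theorem}\label{thm:bg}
For every $d\in\N$ and $\eps>0$ there exists $C$ such that every connected homogeneous Riemannian manifold of dimension $d$ and volume entropy $h$ satisfies
\[
V(R)\le C\,(R/r)^{D_d+\eps}\,e^{ChR}\,V(r)\qquad\text{for all }0<r\le R.
\]
\end{theorem}

The number $D_d$ cannot be reduced, since it is the degree of growth of a filiform nilpotent Lie group of dimension $d$. \cref{thm:bg} does not follow from the classical inequality, because even the left-invariant metrics of diameter $1$ on $\mathrm{SU}(2)$ have no common lower bound on their Ricci curvature. Its consequences include the following.
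\begin{itemize}
\item Eldredge, Gordina and Saloff-Coste \cite{egs} call a Lie group \emph{uniformly doubling} if there is a single constant $C$ such that $V(2r)\le CV(r)$ for all $r>0$ and all left-invariant Riemannian metrics. They conjectured that every compact connected Lie group has this property. It is elementary for tori, and they proved it for $\mathrm{SU}(2)$ and later for quotients of $\mathrm{SU}(2)\times\R^n$ \cite{egs,egs2}; we are not aware of other compact cases. \cref{thm:bg} proves the conjecture. It shows more precisely that a connected Lie group is uniformly doubling if and only if it has polynomial growth, and that the constant may then be taken to depend only on the dimension. The uniform Poincar\'e inequalities, heat-kernel bounds and Harnack inequalities derived from the conjecture in \cite{egs} thus hold on every compact connected Lie group.

\item Li \cite{li} showed that the first positive eigenvalue of the Laplacian of a compact homogeneous manifold $M$ satisfies $\lambda_1\ge\pi^2/(4\diam(M)^2)$. A matching upper bound for left-invariant metrics was conjectured in \cite{egs}; see \cite{jl,lauret} for partial results. Put $r=\diam(M)/2$, take two points $x$ at distance $2r$, and consider the disjointly supported test functions $\max(r-d(x,\cdot),0)$. These give $\lambda_1\le4r^{-2}V(r)/V(r/2)$, so by \cref{thm:bg} every compact connected homogeneous $d$-manifold satisfies $\lambda_1\asymp_d\diam(M)^{-2}$.

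\item By Gromov's compactness criterion, the connected homogeneous $d$-manifolds of volume entropy at most $1$ form a precompact family in the pointed Gromov--Hausdorff topology.
\end{itemize}

The idea of the proof is to show that a scale at which the group looks at most $d$-dimensional is always followed, within a bounded factor, by another such scale. We pass to a limit and approximate the ball by a Lie group $L$. If the entropy is small then $L$ has polynomial growth, so at large scales it resembles a Carnot group, and there all the constants depend only on the dimension. A Brunn--Minkowski-type inequality prevents this dimension from increasing from one step to the next.

Several of the tools are due to others. Lie models of approximate groups were introduced by Hrushovski \cite{hrushovski}. The escape-norm estimates are the form of Gleason's lemmas found by Breuillard, Green and Tao \cite{bgt}, and \cref{lem:flag} is a variant of their proof that the model of a finite approximate group is nilpotent. Carolino \cite{carolino} carried this theory over to locally compact groups. We give proofs of the parts we need. The lower bound in \cref{lem:bm} is a crude version of the non-abelian Brunn--Minkowski inequality of Jing, Tran and Zhang \cite{jtz}. From the work of Tessera and Tointon we use the following.

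\begin{theorem}[Tessera--Tointon {\cite[Theorem 1.2]{tt}}]\label{thm:tt}
For every $K\ge1$ there exists $K'$ such that if $S$ is a symmetric neighbourhood in a locally compact group, and $\mu(S^{2n})\le K\mu(S^n)$ for some integer $n\ge8K^4$, then $\mu(S^{3n})\le K'\mu(S^n)$.
\end{theorem}

Moreover, if a symmetric neighbourhood $A$ satisfies $\mu(A^3)\le K\mu(A)$ then $A^4$ is covered by $K^3$ left translates of $A^2$ \cite[Proposition 6.1]{ttTrof}, so that
\begin{equation}\label{eq:powers}
\mu(A^{2j})\le K^{3j}\mu(A)\qquad\text{for all }j\in\N.
\end{equation}

Our constants come from a compactness argument and are not effective. It would be interesting to know whether the recent quantitative theory of finite approximate groups \cite{gupta} can be adapted to make them so. We also expect the loss in the exponent to be an artefact of the method.
\begin{conjecture}
\cref{thm:bg} holds with $\eps=0$.
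\end{conjecture}

\section{Approximating balls by Lie groups}\label{sec:models}
Fix a non-principal ultrafilter on $\N$; limits in $i$ and the phrase `almost all $i$' refer to it. An \emph{internal} set is an ultraproduct $\bB=\prod B_i$, and we call it open, or a symmetric neighbourhood, if the $B_i$ are. We use \emph{saturation} freely: a countable family of internal sets with the finite intersection property has a common point. We write $\st$ for the standard part of a bounded nonstandard real.

Let $G_i$ be locally compact groups with Haar measures $\mu_i$, and let $A_i\subseteq G_i$ be symmetric neighbourhoods with $\mu_i(A_i)=1$ and $\mu_i(A_i^3)$ bounded. Put $\bG=\bigcup_{j\in\N}\bA^j$. By saturation, each internal subset of $\bG$ lies in some $\bA^j$. By \eqref{eq:powers}, the formula $\mu(\bB)=\lim\mu_i(B_i)$ therefore defines a finite quantity on internal Borel subsets of $\bG$, and it extends to a left-invariant measure, the Loeb measure.

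A \emph{model} is a homomorphism $\pi$ from $\bG$ onto a second countable locally compact group $L$ such that
\begin{itemize}
\item[(M1)] $\pi(\bA)$ is precompact;
\item[(M2)] whenever $F\subseteq U\subseteq L$ with $F$ compact and $U$ open, there is an open internal set $\bB$ with $\pi^{-1}(F)\subseteq\bB\subseteq\pi^{-1}(U)$.
\end{itemize}
If $F$ and $U$ are symmetric and contain the identity, then on replacing $\bB$ by $\bB\cap\bB^{-1}$ we may take it to be a symmetric neighbourhood. The aim of this section is the following result.

\begin{prop}\label{prop:model}
Suppose that $A_i=S_i^{r_i}$, where the $S_i$ are symmetric neighbourhoods and $r_i\to\infty$. Then there is a model $\pi:\bG\to L$ in which $L$ is a Lie group with finitely many connected components.
\end{prop}

We begin with the basic properties of models.

\begin{lemma}\label{lem:basic}
Let $\pi:\bG\to L$ be a model.
\begin{itemize}
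\item[(i)] The image of an internal subset of $\bG$ is compact, and the preimage of a compact set lies in some $\bA^j$.
\item[(ii)] The measure $\lambda=\pi_*\mu$ is a Haar measure on $L$.
\item[(iii)] If $\bB\subseteq\bG$ is an internal symmetric neighbourhood of positive measure and $E=\pi(\bB)$, then $\lambda(E^k)/\lambda(E)\le\mu(\bB^{k+2})/\mu(\bB)$ for all $k\in\N$.
\end{itemize}
\end{lemma}
\begin{proof}
By (M2), the preimage of a compact set $F$ is a countable intersection of open internal subsets of $\bG$, each containing the preimage of a neighbourhood of $F$. This gives the second part of (i). Taking $F$ to be a point and using saturation, we see that images of internal sets are closed, and they are precompact by (M1). It also follows that $\lambda$ is a Borel measure that is finite on compact sets. It is non-zero and left invariant, which proves (ii).

For (iii), let $f$ and $f'$ be the densities with respect to $\lambda$ of the push-forwards of $\mu|_{\bB}$ and $\mu|_{\bB^{k+2}}$. If $g\in\bB^{k+1}$ then $g\bB\subseteq\bB^{k+2}$, so for each $x\in E^{k+1}$ we have $f'(xy)\ge f(y)$ for almost every $y$. By Fubini's theorem there exists $y\in E$ such that $f(y)\ge\mu(\bB)/\lambda(E)$ and $f'\ge f(y)$ almost everywhere on $E^{k+1}y$. This set contains $E^k$, so integrating $f'$ gives the result.
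\end{proof}

We will construct models twice, both times by means of the next lemma.

\begin{lemma}\label{lem:metric}
Let $\rho_i$ be left-invariant pseudometrics on the groups $G_i$. Suppose that
\begin{itemize}
\item[(a)] for each $j$, the sets $A_i^j$ are bounded and totally bounded, uniformly in $i$;
\item[(b)] for some $\delta>0$, the ball of radius $\delta$ about $1$ lies in $A_i^4$ for all $i$;
\item[(c)] there are symmetric neighbourhoods $W_i\subseteq G_i$ whose diameters tend to $0$.
\end{itemize}
Let $Y$ be the metric space obtained from $\bG$ and the pseudometric $\rho=\lim\rho_i$. Let $L$ be the group of isometries of $Y$ induced by left multiplication by elements of $\bG$, with the topology of pointwise convergence. Then the natural map $\pi:\bG\to L$ is a model.
\end{lemma}
\begin{proof}
The image of $\bA^j$ in $Y$ is totally bounded, and is complete by saturation, so it is compact. Hence $Y$ has a dense sequence $y_1,y_2,\ldots$, represented by elements $g_1=1,g_2,\ldots$ of $\bG$, and $x\mapsto(xy_l)_l$ embeds the topological group $L$ in $Y^\N$. The image of $\bA^j$ in $Y^\N$ lies in a product of compact sets and is closed by saturation, so $\pi(\bA^j)$ is compact. By (b), $\pi(\bA^4)$ contains a neighbourhood of the identity. Thus $L$ is second countable and locally compact, and (M1) holds.

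Given $F\subseteq U$ as in (M2), cover $F$ by finitely many basic open sets $\{x:\rho(xy_l,\pi(g_0)y_l)<\eta\text{ for }l\le m\}$, chosen so that $2\eta<\delta$ and the corresponding sets with $2\eta$ in place of $\eta$ lie in $U$. The union $\bB'$ of the associated internal sets, defined by the conditions $\rho_i(gg_l,g_0g_l)<3\eta/2$, is contained in $\bG$ by (b) and lies between $\pi^{-1}(F)$ and $\pi^{-1}(U)$. Finally, choose symmetric neighbourhoods $V_i\subseteq A_i$ such that $g^{-1}V_ig\subseteq W_i$ for all $g\in A_i^i$. Then $\mathbf V\subseteq\ker\pi$ by (c), and $\bB=\bB'\mathbf V$ is open.
\end{proof}

\begin{proof}[Proof of \cref{prop:model}]
Let $f_i=1_{A_i}\ast1_{A_i}$ and $\rho_i(g,g')=\|gf_i-g'f_i\|_2$, where $gf(x)=f(g^{-1}x)$. The function $f_i$ is at most $1$, has integral $1$ and vanishes outside $A_i^2$. Hence $1/\mu_i(A_i^2)\le\|f_i\|_2^2\le1$, and (b) follows. Condition (c) holds because translation is continuous in $L^2$. For $g\in A_i^j$, the function $gf_i$ is the image of the unit vector $1_{gA_i}$ under the operator $u\mapsto u\ast1_{A_i}$ on $L^2(A_i^{j+1})$. This operator has Hilbert--Schmidt norm $\mu_i(A_i^{j+1})^{1/2}\ll_j1$, so it lies within $\eta$ of an operator of rank $O_{j,\eta}(1)$, and (a) follows. \cref{lem:metric} therefore gives a model $\pi:\bG\to L$.

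Write $L^0$ for the identity component of $L$. We claim that $L/L^0$ is compact. By van Dantzig's theorem there is an open subgroup $U$ with $U/L^0$ compact, and it suffices to show that $U$ has finite index. The compact set $\pi(\bA)$ meets only finitely many left cosets of $U$, and it contains $\pi(\bS^j)$ for every $j\in\N$. Hence $\bS^{j+1}\subseteq\bS^j\pi^{-1}(U)$ for some $j\in\N$.

Fix $p\in\N$. Applying (M2) to $U\cap\pi(\bA^{p+1})\subseteq U$ shows that $\mathbf Q=\pi^{-1}(U)\cap\bA^{p+1}$ is internal. Let $r=(r_i)$, and let $l<pr$ be a nonstandard integer such that $\bS^l\subseteq\bS^j\mathbf Q$. Then each element of $\bS^{l+1}$ has the form $su$ with $s\in\bS^j$ and $u\in\pi^{-1}(U)$, and necessarily $u\in\bA^{p+1}$. Thus $\bS^{l+1}\subseteq\bS^j\mathbf Q$. By internal induction $\bA^p\subseteq\bS^j\mathbf Q$, and since $p$ was arbitrary, $L=\pi(\bS^j)U$. This proves the claim.

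By the Gleason--Yamabe theorem \cite{mz}, $L$ now has a compact normal subgroup whose quotient is a Lie group with finitely many components. Composing $\pi$ with the quotient map gives the required model.
\end{proof}

\section{Small entropy implies that the model has polynomial growth}\label{sec:poly}
Throughout this section $\pi:\bG\to L$ is as in \cref{prop:model}, and each $S_i$ generates $G_i$. We prove the following.

\begin{prop}\label{prop:poly}
If $h(S_i)r_i\to0$ then $L$ has polynomial growth.
\end{prop}

Choose a Euclidean norm on the Lie algebra $\fl$ of $L$, and put $U_s=\exp\{X:|X|<s\}$. After rescaling the norm, we may assume that $\exp$ is a diffeomorphism from the ball of radius $20$ onto its image and that $U_2^4\subseteq U_{10}$. Induction on $p$ then gives
\begin{equation}\label{eq:trap}
x,x^2,\ldots,x^p\in U_s\implies x\in U_{s/p}\qquad(s\le10).
\end{equation}
Fix an internal symmetric neighbourhood $\bB$ with $\pi^{-1}(\overline{U_1})\subseteq\bB\subseteq\pi^{-1}(U_2)$. For $g\in G_i$ define the \emph{escape norm} $e(g)=1/\min\{m\ge1:g^m\notin B_i\}$, with $e(g)=0$ if there is no such $m$, and set
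\[
\|g\|=\inf\{e(g_1)+\cdots+e(g_l):g=g_1\cdots g_l\}.
\]
This function is symmetric and subadditive, and it is continuous because $B_i$ is open.

\begin{lemma}\label{lem:gleason}
The following hold for almost all $i$, with implied constants independent of $i$.
\begin{itemize}
\item[(G1)] $\|g\|\le e(g)\ll\|g\|$ for all $g\in G_i$.
\item[(G2)] For each fixed $j$, we have $\|y^{-1}gy\|\ll_j\|g\|$ for all $g\in G_i$ and $y\in A_i^j$.
\item[(G3)] $\|[g,g']\|\ll\|g\|\|g'\|$ for all $g,g'\in B_i$.
\end{itemize}
\end{lemma}
\begin{proof}
We suppress $i$, and assume $B\ne G$, since otherwise $e=0$. By \cref{lem:basic} we have $\mu(B^3)\le K_1\mu(B)$ for some constant $K_1$. Transferring \eqref{eq:trap} from the ultraproduct gives two further facts for almost all $i$. First, if $g,\ldots,g^{10}\in B^4$ then $g\in B$. Second, for all fixed $j$ and $M$ there is a constant $p$ such that
\begin{equation}\label{eq:Q}
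Q^M\subseteq B,\qquad\text{where }Q=\{y^{-1}gy:y\in A^j,\ e(g)<1/p\}.
\end{equation}
Applying \eqref{eq:Q} with $M=1$ to the powers of $g$ gives $e(y^{-1}gy)\le pe(g)$, and (G2) follows.

Write $\partial_gu=gu-u$. Suppose $\psi,\phi:G\to[0,1]$ are Borel functions that equal $1$ on $B$ and vanish outside $B^2$, and put $\Psi=\psi\ast\phi/\mu(B)$. Then $0\le\Psi\le K_1$, $\Psi(1)\ge1$, and $\Psi$ vanishes outside $B^4$. If $g^m\notin B$ then $g^{lm}\notin B^4$ for some $l\le10$, so that $1\le\|\partial_{g^{lm}}\Psi\|_\infty\le10m\|\partial_g\Psi\|_\infty$. Hence
\begin{equation}\label{eq:lower}
e(g)\le10\|\partial_g\Psi\|_\infty.
\end{equation}
We also have $\mu(B)\,\partial_x\partial_g\Psi(z)=\int\partial_g\psi(y)\,\partial_{y^{-1}xy}\phi(y^{-1}z)\,d\mu(y)$, and so
\begin{equation}\label{eq:second}
\|\partial_x\partial_g\Psi\|_\infty\le K_1\|\partial_g\psi\|_\infty\sup_{y\in B^3}\|\partial_{y^{-1}xy}\phi\|_\infty\qquad(g\in B).
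\end{equation}

To prove (G1), let $\sigma>0$ and define $\|\cdot\|_\sigma$ in the same way as $\|\cdot\|$ but with $e+\sigma$ in place of $e$, and with $\|1\|_\sigma=0$. Put $\Delta=\inf_{g\notin B}\|g\|_\sigma>0$. Let $M=\lceil20K_1\rceil$, take $j$ with $B^3\subseteq A^j$, and take $p$ and $Q$ as in \eqref{eq:Q}. Set
\[
\psi(x)=\max\Bigl(0,\,1-\frac1\Delta\inf_{b\in B}\|xb^{-1}\|_\sigma\Bigr),\qquad\phi=\frac1M\sum_{l=0}^{M-1}1_{Q^lB}.
\]
These are lower semicontinuous, and satisfy $\|\partial_g\psi\|_\infty\le\|g\|_\sigma/\Delta$ and $\|\partial_q\phi\|_\infty\le1/M$ for $q\in Q$. Given $g\in B$, let $m=\lceil1/(p(e(g)+\sigma))\rceil$, so that $e(g^l)<1/p$ for $0\le l<m$. The identity
\[
\partial_{g^m}\Psi=m\,\partial_g\Psi+\sum_{l=0}^{m-1}\partial_{g^l}\partial_g\Psi
\]
and \eqref{eq:second} then give
\[
\|\partial_g\Psi\|_\infty\le\frac{K_1}m+\frac{K_1\|g\|_\sigma}{M\Delta}\le K_1\Bigl(p+\frac1{M\Delta}\Bigr)(e(g)+\sigma).
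\]
The resulting bound is trivial for $g\notin B$. Since $\|\partial_g\Psi\|_\infty$ is subadditive in $g$, we may replace $e(g)+\sigma$ by $\|g\|_\sigma$, and \eqref{eq:lower} gives $e(g)\le10K_1(p+1/(M\Delta))\|g\|_\sigma$. Taking the infimum over $g\notin B$ yields $1\le10K_1p\Delta+\frac12$, so that $\Delta\gg1$ uniformly in $\sigma$. Letting $\sigma\to0$ proves (G1).

For (G3), define $\psi$ as above with $\sigma=0$, which is now legitimate, and take $\phi=\psi$. By \eqref{eq:second} and (G2) we have $\|\partial_{g'}\partial_g\Psi\|_\infty\ll\|g\|\|g'\|$, and likewise with $g$ and $g'$ interchanged. Since $\|\partial_{[g,g']}\Psi\|_\infty=\|\partial_g\partial_{g'}\Psi-\partial_{g'}\partial_g\Psi\|_\infty$, the result follows from \eqref{eq:lower}.
\end{proof}

By \cref{lem:gleason}, for almost all $i$ the set $H_i=\{g:\|g\|=0\}$ is a compact normal subgroup of $G_i$, and $\|\cdot\|$ descends to $G_i/H_i$. The small balls for $\|\cdot\|$ are compact, form a base of neighbourhoods of the identity in $G_i/H_i$, and contain no non-trivial subgroup of it. Thus $G_i/H_i$ is a Lie group \cite{mz}. We denote its Lie algebra by $\g_i$.

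We now compare $\g_i$ with $\fl$. For an infinite nonstandard integer $m$, let $\bG_m$ be the set of $g\in\prod G_i$ for which $m\|g\|$ is bounded. This is a normal subgroup of $\bG$. By \eqref{eq:trap} and (G1),
\begin{equation}\label{eq:log}
|\log\pi(z)|\ll\st\|z\|\qquad(z\in\bB).
\end{equation}
It follows that for each $g\in\bG_m$ the formula $\st(l/m)\mapsto\pi(g^l)$, where $l/m$ is bounded, defines a continuous homomorphism $\R\to L$. We write it as $t\mapsto\exp(t\Phi_m(g))$.

\begin{lemma}\label{lem:Phi}
The map $\Phi_m:\bG_m\to(\fl,+)$ is a homomorphism. It satisfies $\Phi_m(ygy^{-1})=\Ad(\pi(y))\Phi_m(g)$ for $y\in\bG$, and
\[
\st(m\,e(g))\le|\Phi_m(g)|\le2\st(m\,e(g)).
\]
In particular, $V_m=\Phi_m(\bG_m)$ is an $\Ad(L)$-invariant subgroup of $\fl$.
\end{lemma}
\begin{proof}
Equivariance is clear. The inequalities hold because $g^l\in\bB$ when $\st(l/m)|\Phi_m(g)|\le1$, whereas $g^l\notin\bB$ when this quantity equals $2$.

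Let $g,g'\in\bG_m$, let $q\in\N$ be large, and put $l=\lfloor m/q\rfloor$. The word $(gg')^l$ can be rearranged into $g^lg'^l$ by at most $l^2$ transpositions of adjacent letters. Each of these multiplies the word on the right by a conjugate of $[g,g']^{\pm1}$ by a suffix, and every such suffix lies in $\bB$ by (G1). By (G2) and (G3), $(gg')^l=g^lg'^lz$ with $\|z\|=O(q^{-2})$. Hence, by \eqref{eq:log},
\[
\exp(\Phi_m(gg')/q)=\exp(\Phi_m(g)/q)\exp(\Phi_m(g')/q)\exp(O(q^{-2})).
\]
Letting $q\to\infty$ shows that $\Phi_m$ is additive.
\end{proof}

When $m$ is large enough, the group $V_m$ is a copy of $\g_i$.

\begin{lemma}\label{lem:lie}
There is an infinite $m_0$ such that $V_{m_0}$ is a subspace of $\fl$ of dimension $\dim\g_i$ for almost all $i$, and such that for each $y=(y_i)\in\bG$ the spectral radius of $\Ad(y_i)$ on $\g_i$ converges to that of $\Ad(\pi(y))$ on $V_{m_0}$.
\end{lemma}
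\begin{proof}
For $X\in\g_i$ put $|X|_i=\sup_{t>0}\|\exp tX\|/t$, which by subadditivity is also the limit as $t\to0$. This is finite. Indeed, by (G1) there is $\tau>0$ such that every lift of $\exp sX$ lies in $B_i$ for $|s|\le\tau$, and then $\|\exp tX\|\le t/\tau$. It is positive for $X\ne0$, and it satisfies the triangle inequality by the Lie product formula, so it is a norm. The continuous functions $2^l\|\exp(2^{-l}X)\|$ increase to $|X|_i$, so Dini's theorem shows that $\|\exp X\|/|X|_i\to1$ as $X\to0$.

We may therefore choose integers $m_{0,i}\ge i$ so large that the following hold in $G_i/H_i$.
\begin{itemize}
\item Every $g$ with $\|g\|\le i/m_{0,i}$ has the form $\exp X$ with $|X|_i\le2\|g\|$.
\item If $|X|_i\le i/m_{0,i}$ then $\|\exp X\|\ge|X|_i/2$.
\item If $|X|_i,|Y|_i\le i/m_{0,i}$ then $\|\exp(-X-Y)\exp X\exp Y\|\le1/(im_{0,i})$.
\end{itemize}
By \cref{lem:Phi} and (G1), the map $X\mapsto\Phi_{m_0}(\exp(X/m_0))$ does not depend on the choice of lift, and induces an additive bi-Lipschitz bijection from the ultralimit of the normed spaces $\g_i$ onto $V_{m_0}$. Such a map is linear. The ultralimit is thus finite-dimensional, and so has the same dimension as almost all the $\g_i$. The operators $\Ad(y_i)$ are bounded by (G2), and the bijection is equivariant. Hence, in Auerbach bases of the $\g_i$, their matrices converge to a matrix of $\Ad(\pi(y))$ on $V_{m_0}$.
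\end{proof}

The remaining directions in $\fl$ come from discrete parts of the groups, and we show next that they cause no expansion.

\begin{lemma}\label{lem:flag}
For each $x\in L^0$, every eigenvalue of $\Ad(x)$ on $\fl/V_{m_0}$ equals $1$.
\end{lemma}
\begin{proof}
Suppose $m'$ is infinite and $W=\Span V_{m'}\ne\fl$. We will find an infinite $m$ such that $V_m\supsetneq W$ and $V_m/W$ is discrete. The connected group $L^0$ then acts trivially on $(\Span V_m)/W$, and the lemma follows by repeating this step, starting from $m'=m_0$.

Let $F=\{X:|X|\le\frac34,\ \operatorname{dist}(X,W)\ge\frac12\}$. By (M2) there is an internal set $\mathbf D$ lying between the preimages of $\exp F$ and $\exp\{X:|X|<1,\ X\notin W\}$. Call a nonstandard integer $m$ \emph{transverse} if there exists $g$ with $g,g^2,\ldots,g^m\in\bB$ and $g^m\in\mathbf D$. This is an internal property. Every standard $m$ is transverse, since we may lift $\exp(X/m)$ for some $X\in F$. For infinite $m$, \cref{lem:Phi} gives
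\begin{equation}\label{eq:transverse}
V_m\cap F\ne\varnothing\implies m\text{ is transverse}\implies V_m\not\subseteq W.
\end{equation}
If $m\ge m'$ and $g\in\bG_m$, then $g^{\lfloor m/m'\rfloor}\in\bG_{m'}$, and its image under $\Phi_{m'}$ is a non-zero multiple of $\Phi_m(g)$. Hence $V_m\subseteq W$, and $m$ is not transverse.

There is therefore a largest transverse $m$. It is infinite and less than $m'$, and $V_m\not\subseteq W$. The ratio $m'/m$ must be infinite, since otherwise $V_m$ would be a scalar multiple of $V_{m'}$. For $g\in\bG_{m'}$ and $s\in\R$ we consequently have $\Phi_m(g^{\lfloor sm'/m\rfloor})=s\Phi_{m'}(g)$, and so $W\subseteq V_m$. Finally, $2m$ is not transverse, so by \eqref{eq:transverse} the group $V_{2m}=2V_m$ misses $F$. The group $V_{2m}\cap W^\perp$ thus has no element of norm between $\frac12$ and $\frac34$, and hence no non-zero element of norm at most $\frac14$. This shows that $V_m/W$ is discrete.
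\end{proof}

It remains to convert expansion in $\g_i$ into entropy. Only finitely many monic integer polynomials of degree at most $d$ have all their roots of modulus at most $2$. We may therefore fix $\delta_d>0$ such that no integer matrix of size at most $d$ has spectral radius in $(1,1+\delta_d)$.

\begin{lemma}\label{lem:entropy}
Let $G$ be a Lie group of dimension at most $d$ with a symmetric neighbourhood $S$. Suppose that $g\in S^R$, and that $\Ad(g)$ has spectral radius $\rho\in(1,1+\delta_d)$. If $q\in\N$ satisfies $\rho^q\ge3$, then $h(S)\ge\log2/(2qR+1)$.
\end{lemma}
\begin{proof}
Let $\zeta$ be an eigenvalue of modulus $\rho$, and let $V\cong\R$ or $\mathbb C$ be an irreducible invariant subspace of the Lie algebra on which $\Ad(g)$ is multiplication by $\zeta$. We have $[V,V]=0$, since $\rho^2$ is not an eigenvalue. The closure of $\exp V$ is thus a connected abelian Lie group, isomorphic to $\R^a\times T$ with $T$ a torus, and $g$ normalises $T$. If $V$ were contained in the Lie algebra of $T$, then $g$ would act on $T$ by an integer matrix of spectral radius $\rho$, which is impossible. By irreducibility, $V$ therefore projects injectively to $\R^a$, and so $\exp:V\to G$ is proper.

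Choose a non-zero $X\in V$ with $\exp X\in S$. For $\theta\in\{0,1\}^j$ put
\[
u_\theta=\prod_{l=0}^{j-1}g^{ql}\exp(\theta_lX)g^{-ql}=\exp\Bigl(\sum_{l=0}^{j-1}\theta_l\zeta^{ql}X\Bigr).
\]
The product telescopes, so $u_\theta\in S^{j(2qR+1)}$. The $2^j$ vectors on the right are $|X|/2$-separated, so by properness the sets $u_\theta S$ overlap with multiplicity bounded independently of $j$. Hence $\mu(S^{j(2qR+1)+1})\ge c2^j$ for some $c>0$ independent of $j$.
\end{proof}

\begin{proof}[Proof of \cref{prop:poly}]
By the theorem of Guivarc'h and Jenkins \cite{guivarch,jenkins}, a connected Lie group has polynomial growth if all the eigenvalues in its adjoint representation have modulus $1$. If $L$ does not have polynomial growth, then by \cref{lem:flag} some element of $L^0$ has spectral radius greater than $1$ on $V_{m_0}$. Since $L^0$ is connected, some $x\in L^0$ has spectral radius in $(1,1+\delta_{\dim L})$ on $V_{m_0}$. Write $x=\pi(y)$ with $y\in\bA^j$. Passing to the quotient by the compact group $H_i$ does not change the entropy, so \cref{lem:lie,lem:entropy} give $h(S_i)\gg1/r_i$ for almost all $i$. This contradicts the hypothesis.
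\end{proof}

\section{Detecting dimension by the growth of a set}
In this section $L$ is a Lie group of polynomial growth with finitely many components, and $\lambda$ is a Haar measure on it. Write $\nu(L)$ for the codimension of a maximal compact subgroup. We show that $\nu(L)$ is the smallest exponent with which a subset of $L$ can grow. We start with the lower bound.

\begin{lemma}\label{lem:bm}
If $\nu(L)\ge d+1$, then every compact symmetric set $E\subseteq L$ containing the identity satisfies $\lambda(E^{3^{d+3}l})\ge l^{d+1}\lambda(E)$ for all $l\in\N$.
\end{lemma}
\begin{proof}
By outer regularity it suffices to consider symmetric neighbourhoods $E$. For a locally compact group $P$, let $\gamma_P(l)\ge1$ be the infimum of $\lambda_P(E^l)/\lambda_P(E)$ over its symmetric neighbourhoods. Clearly $\gamma_\R(l)\ge l$.

Let $P'$ be a closed normal subgroup of $P$. Write $\bar E$ for the image of $E$ in $P/P'$, and put $E'=E^2\cap P'$. If $x\in E$ then $x^{-1}E\cap P'\subseteq E'$, and if $x\in E^l$ then $x^{-1}E^{3l}\cap P'\supseteq E'^l$. The quotient integral formula therefore gives
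\[
\lambda_P(E)\le\lambda_{P/P'}(\bar E)\lambda_{P'}(E'),\qquad\lambda_P(E^{3l})\ge\lambda_{P/P'}(\bar E^l)\lambda_{P'}(E'^l).
\]
Hence $\gamma_P(3l)\ge\gamma_{P/P'}(l)\gamma_{P'}(l)$.

Let $R$ be the solvable radical of $L^0$. The quotient $L/R$ is compact, because $L$ has polynomial growth. The closure of $[R,R]$ is connected and nilpotent, so it is simply connected modulo a central torus, and the quotient of $R$ by it is the product of a torus and a vector group. Thus $L$ has a subnormal series of closed subgroups that begins with two compact quotients, continues with $\nu(L)$ quotients isomorphic to $\R$, and ends at a torus. Applying the inequality above to the first $d+3$ steps proves the lemma.
\end{proof}

For the upper bound, it is essential that the constant should not depend on $L$ or on its generating set.

\begin{prop}\label{prop:box}
For all $d\ge0$ and $k\in\N$ there exists $c(d,k)>0$ such that the following holds. Suppose that $\nu(L)\le d$, and let $\Sigma$ be a symmetric neighbourhood generating $L$. Then for infinitely many $t\in\N$ there is a symmetric neighbourhood $B\subseteq\Sigma^t$ with
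\[
\lambda(B)\ge c(d,k)\lambda(\Sigma^t)\qquad\text{and}\qquad\lambda(B^k)\le\tfrac32k^d\lambda(B).
\]
\end{prop}

Recall that a \emph{sub-Finsler Carnot group} is a simply connected nilpotent Lie group $N$ whose Lie algebra is graded as $\bigoplus_j\fn_j$ and generated by $\fn_1$, equipped with the left-invariant path metric defined by a norm on $\fn_1$. We use two known results. The first is due to Breuillard \cite[\S1]{breuillard}, extending work of Pansu.

\begin{theorem}[Breuillard]\label{thm:cone}
Let $d_\Sigma$ be the word metric of a symmetric neighbourhood $\Sigma$ generating $L$. As $t\to\infty$, the pointed spaces $(L,d_\Sigma/t)$ converge in the Gromov--Hausdorff sense to a sub-Finsler Carnot group $N$ of dimension $\nu(L)$. Moreover, $\lambda(\Sigma^t)/t^D$ converges to a positive limit, where $D=\sum_jj\dim\fn_j$.
\end{theorem}

The reference uses compact generating sets, but the word metrics of $\Sigma$ and $\overline\Sigma$ differ by at most $1$. It describes $N$ as the graded nilshadow of a simply connected solvable Lie group quasi-isometric to $L$. This group has dimension $\nu(L)$, because $\nu$ is the asymptotic dimension \cite{cg} and so is a quasi-isometry invariant. Note that $\nu(L)\le d$ implies $D\le D_d$.

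The second result is the theorem of Le Donne and Ottazzi \cite{lo} that every isometry of a sub-Finsler Carnot group that fixes the identity is an automorphism.

\begin{lemma}\label{lem:ballbox}
Let $N$ be a sub-Finsler Carnot group of dimension at most $d$, and write $N(s)$ for its closed ball of radius $s$ about the identity. There is a symmetric convex body $\Omega$ in its Lie algebra, invariant under all isometries fixing the identity, such that for some $C_d$ depending only on $d$ we have
\[
[\Omega,\Omega]\subseteq C_d\Omega,\qquad N(1)\subseteq\exp(C_d\Omega),\qquad\exp(\Omega/C_d)\subseteq N(\tfrac12).
\]
\end{lemma}
\begin{proof}
Let $\Omega_1$ be the unit ball of $\fn_1$. Let $\Omega_j$ be the convex hull of the iterated brackets $[u_1,[u_2,\ldots,u_j]]$ with all $u_l\in\Omega_1$, and put $\Omega=\sum_j\Omega_j$. A vector $X$ lies in $\Omega_1$ if and only if $\exp(tX)\in N(t)$ for all $t>0$, so isometric automorphisms preserve $\Omega_1$ and hence $\Omega$. The Jacobi identity gives $[\Omega_a,\Omega_b]\subseteq2^{a-1}\Omega_{a+b}$, which proves the first inclusion.

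A horizontal path $\exp X(t)$ of speed at most $1$ satisfies $X'=\frac{\ad X}{1-e^{-\ad X}}u$ with $u(t)\in\Omega_1$. The $j$th layer of the right-hand side involves only the lower layers of $X$, so the second inclusion follows by induction on $j$.

For the third, we show by downward induction on $j$ that $\exp(s\sum_{l\ge j}\Omega_l)\subseteq N(O_{d,s}(1))$ for each $s$. Let $X\in s\sum_{l\ge j}\Omega_l$. By Carath\'eodory's theorem, its $j$th layer is a sum of $O_{d,s}(1)$ iterated brackets of elements of $\Omega_1$. The product $g$ of the corresponding group commutators lies in $N(O_{d,s}(1))$, and the Baker--Campbell--Hausdorff formula shows that $g^{-1}\exp X\in\exp(O_{d,s}(1)\sum_{l>j}\Omega_l)$. This completes the induction. Applying a dilation to the case $j=s=1$ gives the third inclusion.
\end{proof}

\begin{proof}[Proof of \cref{prop:box}]
If $L$ is compact then we may take $B=\Sigma^t=L$ for large $t$, so assume that it is not. Apply the construction of \cref{sec:models} with $G_t=L$ and $A_t=\Sigma^t$. By \cref{thm:cone}, these sets have bounded tripling and the metrics $d_\Sigma/t$ satisfy the hypotheses of \cref{lem:metric}. We obtain a model $\pi:\bG\to\Lambda$, where $\Lambda$ is a group of isometries acting transitively and properly on $N$.

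Let $\Omega$ be as in \cref{lem:ballbox}, and put $F_s=\{x\in\Lambda:x(1)\in\exp(s\Omega)\}$. Each $x\in\Lambda$ is the composition of a left translation with an automorphism preserving $\Omega$, so the compact sets $F_s$ are symmetric. For the same reason $\Lambda$ preserves Lebesgue measure on $N$. By uniqueness of invariant measures, the Haar measure of $F_s$ is therefore proportional to $s^{\dim N}$.

Fix $\eta\in(0,1)$, depending only on $d$, with $(1+2\eta)^d<\frac32$. The Baker--Campbell--Hausdorff formula and the first inclusion of \cref{lem:ballbox} give $F_s^k\subseteq F_{ks+O_{d,k}(s^2)}$ for $s\le1$. Hence we may choose $\delta=\delta(d,k)<1/(2C_d)$ such that $F_{(1+\eta)\delta}^k\subseteq F_{(1+2\eta)k\delta}$. By (M2), there is an internal symmetric neighbourhood $\bB$ between $\pi^{-1}(F_\delta)$ and $\pi^{-1}(F_{(1+\eta)\delta})$. The other two inclusions of \cref{lem:ballbox} show that $\bB\subseteq\bA\subseteq\pi^{-1}(F_{C_d})$. By \cref{lem:basic}(ii),
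\[
\mu(\bB)\ge(\delta/C_d)^d\mu(\bA)\qquad\text{and}\qquad\mu(\bB^k)<\tfrac32k^d\mu(\bB).
\]
The sets $B_t$ thus have the required properties for almost all $t$, with $c(d,k)=\frac12(\delta/C_d)^d$.
\end{proof}

\section{Small doubling at one scale controls all larger scales}
For each $d\ge0$ fix an integer $l_d$ so large that $k_d=3^{d+3}l_d+2$ satisfies $l_d^{d+1}>2k_d^d$, and put
\[
c_d=\min\Bigl(\frac{c(d,k_d)}{4\cdot8^{D_d}},\ \frac1{2\cdot3^d}\Bigr).
\]
Given a symmetric neighbourhood $S$ in a locally compact group, call a scale $r\in\N$ \emph{$d$-good} if there is a symmetric neighbourhood $B\subseteq S^r$ such that
\[
\mu(B)\ge c_d\,\mu(S^{3r})\qquad\text{and}\qquad\mu(B^{k_d})\le2k_d^d\,\mu(B).
\]
In particular, the tripling at a $d$-good scale is at most $1/c_d$. The heart of the argument is that this property reproduces itself with no loss in $d$ or $c_d$.

\begin{prop}\label{prop:step}
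Let $S$ be a symmetric neighbourhood in a locally compact group, with entropy $h$.
\begin{itemize}
\item[(i)] For every $K\ge1$ there exists $T=T_1(K)$ with the following property. If $r\ge T$, $hr\le1/T$ and $\mu(S^{3r})\le K\mu(S^r)$, then $tr$ is $d$-good for some integers $d\le T$ and $2\le t\le T$.
\item[(ii)] For all $d\ge0$ and $\eps>0$ there exists $T=T_2(d,\eps)$ with the following property. If $r\ge T$, $hr\le1/T$ and $r$ is $d$-good, then for some integer $2\le t\le T$ the scale $tr$ is $d$-good and $\mu(S^{tr})\le t^{D_d+\eps}\mu(S^r)$.
\end{itemize}
\end{prop}
\begin{proof}
Suppose that (i) or (ii) fails, and for each $i$ let $(G_i,S_i,r_i)$ be a counterexample with $T=i$. Passing to an open subgroup, we may assume that $S_i$ generates $G_i$. The sets $A_i=S_i^{r_i}$ have bounded tripling, $r_i\to\infty$, and $h(S_i)r_i\to0$. Normalise so that $\mu_i(A_i)=1$. By \cref{prop:model,prop:poly} there is a model $\pi:\bG\to L$ in which $L$ is a Lie group of polynomial growth with finitely many components. Let $\lambda=\pi_*\mu$.

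In case (i), put $d=\nu(L)$ and $\eps=1$. In case (ii) we claim that $\nu(L)\le d$. Indeed, the sets witnessing that the $r_i$ are $d$-good form an internal symmetric neighbourhood of positive measure. By \cref{lem:basic}, its image $E_0$ is compact, has positive measure, and satisfies $\lambda(E_0^{k_d-2})\le2k_d^d\lambda(E_0)<l_d^{d+1}\lambda(E_0)$. The claim follows from \cref{lem:bm}.

The set $E=\pi(\bA)$ is compact and symmetric, generates $L$, and has positive measure, so $E^2$ contains a neighbourhood of the identity. The interior $\Sigma$ of $E^4$ is therefore a symmetric neighbourhood containing $E^2$. By \cref{lem:basic} and \cref{thm:cone}, all sufficiently large $t\in\N$ satisfy
\[
\ker\pi\subseteq\bA^t,\qquad\lambda(\Sigma^{8t})\le2\cdot8^{D_d}\lambda(\Sigma^t),\qquad\lambda(\Sigma^{3t})<(5t)^{D_d+\eps}.
\]
Choose such a $t$ for which \cref{prop:box}, with $k=k_d$, provides a set $U\subseteq\Sigma^t$. Let $F\subseteq U$ be a compact symmetric set containing the identity with $\lambda(F)\ge\frac45\lambda(U)$. Let $\bB$ be an internal symmetric neighbourhood between $\pi^{-1}(F)$ and $\pi^{-1}(U)$. Then $\bB\subseteq\bA^{4t}\ker\pi\subseteq\bA^{5t}$, and
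\begin{align*}
\mu(\bB^{k_d})&\le\lambda(U^{k_d})\le\tfrac32k_d^d\,\lambda(U)<2k_d^d\,\mu(\bB),\\
\mu(\bB)&\ge\tfrac45c(d,k_d)\lambda(\Sigma^t)>c_d\,\lambda(\Sigma^{8t})\ge c_d\,\mu(\bA^{15t}),\\
\mu(\bA^{5t})&\le\lambda(\Sigma^{3t})<(5t)^{D_d+\eps}\mu(\bA).
\end{align*}
Thus for almost all $i$ the scale $5tr_i$ is $d$-good and $\mu_i(S_i^{5tr_i})\le(5t)^{D_d+\eps}\mu_i(S_i^{r_i})$. Once $i\ge\max(5t,d)$, this contradicts the choice of $(G_i,S_i,r_i)$.
\end{proof}

Iterating the second part gives control of all larger scales.

\begin{prop}\label{prop:iterate}
For all $d\ge0$ and $\eps>0$ there exists $C$ such that the following holds. If $S$ is a symmetric neighbourhood with entropy $h$, and $r_0\ge T_2(d,\eps)$ is $d$-good, then
\[
\mu(S^M)\le C(M/m)^{D_d+\eps}e^{ChM}\mu(S^m)\qquad\text{for all }M\ge m\ge r_0.
\]
\end{prop}
\begin{proof}
Write $T=T_2(d,\eps)$. Applying \cref{prop:step}(ii) for as long as possible produces $d$-good scales $r_0<r_1<\cdots$ with
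\[
r_{j+1}\le Tr_j\qquad\text{and}\qquad\mu(S^{r_{j+1}})\le(r_{j+1}/r_j)^{D_d+\eps}\mu(S^{r_j}).
\]
The sequence is either infinite or ends at a term exceeding $1/(Th)$. Let $r$ and $r'$ be its largest terms not exceeding $m$ and $M$, respectively. Whether or not $r'$ is the last term, we have $M/r'\le T(1+hM)$. Hence \eqref{eq:powers}, applied to $S^{r'}$, gives
\[
\mu(S^M)\le c_d^{-3\lceil T(1+hM)\rceil}\mu(S^{r'}).
\]
Moreover $\mu(S^{r'})\le(r'/r)^{D_d+\eps}\mu(S^m)$. Either $r'=r$, or else $r$ is not the last term and so $r\ge m/T$. In both cases $r'/r\le TM/m$, and the result follows.
\end{proof}

\begin{proof}[Proof of \cref{thm:main}]
Let $K'$ be as in \cref{thm:tt}, and put $T=T_1(K')$. Let $n_0$ be the maximum of $8K^4$, $T$ and the numbers $T_2(d,1)$ with $d\le T$. Write $h=h(S)$, and let $m\ge n$. By \cref{thm:tt} we have $\mu(S^{3n})\le K'\mu(S^n)$.

If $hn>1/T$ or $m<Tn$, then $m/n\le T(1+hm)$, and the required bound follows from \eqref{eq:powers} applied to $S^n$. Otherwise, \cref{prop:step}(i) provides a $d$-good scale between $n$ and $m$ for some $d\le T$, and we apply \cref{prop:iterate} with $\eps=1$ and $M=2m$.
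\end{proof}

\begin{proof}[Proof of \cref{thm:bg}]
Let $G$ be the isometry group of the manifold, which acts properly and transitively, and fix a point $o$. Normalise Haar measure so that it pushes forward under $g\mapsto go$ to the Riemannian volume. For $\eta>0$, the set $S=\{g\in G:d(o,go)<\eta\}$ is a symmetric neighbourhood. Subdividing geodesics shows that $S^m=\{g:d(o,go)<m\eta\}$, so $\mu(S^m)=V(m\eta)$ and $h(S)=\eta h$.

Fix an integer $r_0\ge T_2(d,\eps)$. As $s\to0$, the ratio $V(s)/s^d$ tends to a positive limit. For all sufficiently small $\eta$ the scale $r_0$ is therefore $d$-good, as witnessed by $B=S^{r_0}$. Given $0<r\le R$, apply \cref{prop:iterate} with $m=\lfloor r/\eta\rfloor$ and $M=\lceil R/\eta\rceil$, and let $\eta\to0$.
\end{proof}

\end{document}
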